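\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rems}{Remarks}[section]
\newenvironment{pf}{\par\noindent{\bf Proof:} }{\hfill{\bf Q.E.D.}\par\medskip}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\X}{\mathcal{X}}

\begin{document}
\title{On the symplectic actions of $\SL_n(\Z[1/p])$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $p$ be a prime and $n\geq 4$. We prove that every action of a finite index
subgroup of $\SL_n(\Z[1/p])$ by symplectomorphisms of a closed symplectic
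manifold factors through a finite group. Nothing is assumed about the dimension
or the topology of the manifold, and the action need not be Hamiltonian. The
same holds for $n=3$ if the class of the symplectic form is rational.
\end{abstract}

\section{Introduction}

Zimmer's programme (cf.\ \cite{Fis11}) predicts that a lattice of higher rank
acts on a compact manifold only for algebraic reasons. Most results in this
direction bound the dimension. For instance, Brown, Fisher and Hurtado
\cite{BFH20} showed that a smooth volume preserving action of a finite index
subgroup of $\SL_n(\Z)$, $n\geq3$, on a closed manifold of dimension less than
$n$ has finite image.

On a closed symplectic manifold $(M,\omega)$ one expects obstructions which do
not depend on the dimension. A noncompact simple Lie group with finite centre
does not embed into the group $\Ham(M,\omega)$ of Hamiltonian diffeomorphisms,
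neither smoothly (Delzant \cite{Del95}) nor abstractly (K\k{e}dra, Libman and
Martin \cite{KLM23}). The corresponding problem for lattices goes back to
Polterovich \cite{Pol02}: {\em can a non-uniform irreducible lattice of higher
rank have infinite image in $\Ham(M,\omega)$?} For lattices in real groups he
gave a negative answer when $\pi_2(M)=0$. Franks and Handel \cite{FH03} treated
finite index subgroups of $\SL_n(\Z)$ on all closed surfaces. Charles and
Polterovich \cite{CP22} used quantization to exclude faithful Hamiltonian
actions of certain groups on many further manifolds, but their obstruction
vanishes for residually finite groups.

We consider the group
\begin{equation}
 \Gamma:=\SL_n(\Z[1/p]),\qquad n\geq 3,\quad p\mbox{ prime},
\end{equation}
a non-uniform irreducible lattice in $\SL_n(\R)\times\SL_n(\Q_p)$. The results
of \cite{BFH20,FH03,Pol02} apply to it through its subgroup $\SL_n(\Z)$. They
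leave open what happens in large dimension when $\pi_2(M)\neq0$. Preservation of
volume is no obstruction there, because $\Gamma$ acts on the compact quotients
of $\SL_n(\R)$.

We settle the problem for these lattices when $n\geq 4$, and for all symplectic
actions. Firstly, {\em if $n\geq4$, every symplectic action of a finite index
subgroup of $\Gamma$ on any closed symplectic manifold has finite image.}\\
Secondly, {\em the same is true for $n=3$ if $[\omega]$ is rational}, by which we
mean a real multiple of an integral class. To my knowledge no infinite finitely
generated linear group was known to have only finite actions on all closed
symplectic manifolds. The proof uses the $p$-adic factor in an essential way and
does not settle the problem for Hamiltonian actions of $\SL_n(\Z)$.

In Section 2 we lift the action to a torus bundle. This is the Kostant--Souriau
construction \cite{Kos70}, with a measurable correction when $[\omega]$ is not
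rational. In Section 3 we show that elements of $\Gamma$ which are close to $1$
in $\SL_n(\R)$ obey a Taylor formula, uniformly at all small scales
(Theorem~\ref{taylor}). The idea of applying property (T) to kernels
concentrated near the diagonal is Zimmer's \cite{Zim91}. The passage to one
factor of the ambient group by induction follows Shalom \cite{Sha00}, and the
scaling of the fibre direction is that of Pansu's differential \cite{Pan89}.\\
In Section 4 we compute the displacement of elements which act close to the
identity. It turns out to be asymptotically vertical, and its vertical part
behaves like an equivariant moment map. Such a map has to vanish, and this leads
to the result (Theorem~\ref{main}).

Notation: We put $G:=\SL_n(\R)$ and $H:=\SL_n(\Q_p)$. The group $\Gamma$ is dense
in each of them, and $H$, $\Gamma$ and $\SL_n(\Z)$ have property (T), see
\cite{Mar91,BHV08}. The matrix units are $E_{ab}$, and $e_{ab}(t):=1+tE_{ab}$
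for $a\neq b$. Manifolds and diffeomorphisms are $C^\infty$, and Hilbert spaces
are separable. The torus $T:=\R^s/\Z^s$ and its actions are written additively.

\section{The prequantization procedure for lattice actions}

The following known results will be used.

\begin{theorem}\label{known}
Let $\Gamma'$ be a subgroup of finite index in $\Gamma$.
\begin{enumerate}
\item {\rm (Margulis \cite{Mar91})} An infinite normal subgroup of $\Gamma'$ has
finite index.
\item {\rm (Zimmer's cocycle superrigidity, in the form of Fisher and Margulis
\cite[Theorem 1.4]{FM03})} Let $\Gamma'$ act ergodically on a standard
probability space $(X,\nu)$, preserving $\nu$. Let
$D:\Gamma'\times X\to\Sp_{2m}(\R)$ be a measurable cocycle such that each
$D(\gamma,\cdot)$ is bounded. Then there are a measurable map
$\psi:X\to\Sp_{2m}(\R)$, a continuous homomorphism $\Pi:G\to\Sp_{2m}(\R)$, a
compact subgroup $K$ centralizing $\Pi(G)$, and a $K$-valued cocycle $c$ with
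\begin{equation}\label{super}
 D(\gamma,x)\,\psi(x)=\psi(\gamma x)\,\Pi(\gamma)\,c(\gamma,x)
 \qquad\mbox{almost everywhere.}
\end{equation}
\item {\rm (Bader and Sauer \cite{BS23}; the second statement goes back to
Garland \cite{Gar73} and Casselman \cite{Cas74})} If $n\geq4$, then
$H^2(\SL_n(\Z),V)=0$ for every unitary representation $V$, and
$H^2_{\rm cont}(H,W)=0$ for every continuous unitary representation $W$.
\item {\rm (Thurston \cite{Thu74})} Let a finitely generated group $E$ with
$\mathrm{Hom}(E,\R)=0$ act by diffeomorphisms on a connected manifold. If $E$
fixes a point and acts trivially on the tangent space there, the action is
trivial.
\end{enumerate}
\end{theorem}

In \cite{FM03} the map $\Pi$ is defined on $G\times H$, but a continuous
homomorphism from $H$ to a Lie group is trivial. For trivial coefficients the
first statement of part 3 is a consequence of the finiteness of
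$H_2(\SL_n(\Z),\Z)$, see \cite{vdK74}. Part 3 will be needed only when
$[\omega]$ is not rational.

\begin{lemma}\label{H2}
If $n\geq4$ and $\Gamma'$ has finite index in $\Gamma$, then $H^2(\Gamma',V)=0$
for every unitary or orthogonal representation $V$ of $\Gamma'$.
\end{lemma}
\begin{pf}
By complexification and Shapiro's lemma we may assume that $V$ is unitary and
$\Gamma'=\Gamma$. Both $H$ and its dense subgroup $\Gamma$ act on the
Bruhat--Tits building of $H$, which is contractible, with a closed chamber as
fundamental domain. The stabilizer $\Gamma_F=\Gamma\cap H_F$ of a face $F$ of
this chamber has finite index in a conjugate of $\SL_n(\Z)$. By property (T),
Theorem~\ref{known}.3 and Shapiro's lemma,
$H^1(\Gamma_F,V)=H^2(\Gamma_F,V)=0$. The spectral sequence of the action thus
identifies $H^2(\Gamma,V)$ with the second cohomology of the complex
$C^k=\bigoplus_{\dim F=k}V^{\Gamma_F}$.

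Let $W$ be the closure of the union of the spaces $V^{\Gamma\cap U}$, where $U$
runs through the compact open subgroups of $H$. The representation of $\Gamma$
on $W$ extends continuously to $H$, and $W^{H_F}=V^{\Gamma_F}$. So the same
complex computes $H^2_{\rm cont}(H,W)$, which is zero.
\end{pf}

Let $(M,\omega)$ be a closed symplectic manifold of dimension $2m>0$, not
necessarily connected, and let $\mu$ be its normalized Liouville measure.

\begin{defi}
A symplectic action of $\Gamma$ on $M$ is {\em prequantized} if we are given
\begin{enumerate}
\item a linear form $\lambda:\R^s\to\R$ and a principal $T$-bundle $P\to M$ with
a connection form $A$ whose curvature satisfies $\lambda(dA)=\omega$;
\item for each $\gamma\in\Gamma$ a smooth $T$-equivariant lift
$\tilde\gamma:P\to P$ preserving $\lambda(A)$, and a measurable function
$f_\gamma:M\to\ker\lambda$, such that
\[
 \hat\gamma(u):=\tilde\gamma(u)+f_\gamma(x)\qquad(u\in P_x)
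\]
defines an action of $\Gamma$ on the part of $P$ above some invariant set of
full measure.
\end{enumerate}
\end{defi}

The maps $\hat\gamma$ preserve the measure on $P$ given by $\mu$ and the Haar
measure of the fibres.

\begin{prop}\label{lift}
Let a finite index subgroup $\Gamma'\subset\Gamma$ act symplectically on a closed
connected manifold $(M_0,\omega_0)$ of positive dimension. Suppose that $n\geq4$
or that $[\omega_0]$ is rational. Then for some finite index subgroup
$\Gamma_0\subset\Gamma'$ the induced action of $\Gamma$ on
\[
 M:=\Gamma\times_{\Gamma_0}(M_0\times M_0),
\]
with the form $\omega_0\oplus(-\omega_0)$ on each component, can be prequantized.
\end{prop}
\begin{pf}
Write $[\omega_0]=\sum_{i=1}^s\lambda_ia_i$ with $a_i\in H^2(M_0,\Z)$ and with
$\lambda_1,\dots,\lambda_s$ linearly independent over $\Q$. In the rational case
take $s=1$. Choose closed forms $\omega_i$ representing the $a_i$ such that
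$\sum\lambda_i\omega_i=\omega_0$, and a $T$-bundle $P_0\to M_0$ with a connection
$A_0$ of curvature $(\omega_1,\dots,\omega_s)$.

The action of $\Gamma'$ on $H^*(M_0,\Z)$ has finite image. Indeed, apply
Theorem~\ref{known}.2 to a one-point space and to the representation on the free
part, viewed in $\mathrm{GL}_d(\Z)\subset\Sp_{2d}(\R)$. For a suitable $N\geq1$
all $e_{12}(Np^{-j})$, $j\geq0$, lie in $\Gamma'$. By (\ref{super}) their images
are bounded, so two of them coincide. Hence the kernel is infinite, and
Theorem~\ref{known}.1 applies. We may therefore assume that $\Gamma'$ acts
trivially on $H^*(M_0,\Z)$.

Then each $\gamma\in\Gamma'$ has a smooth $T$-equivariant lift $\tilde\gamma$, and
$\tilde\gamma^*\lambda(A_0)-\lambda(A_0)$ is the pull-back of a closed one-form
on $M_0$. Its class in $H^1(M_0,\R)/\lambda(H^1(M_0,\Z^s))$ does not depend on the
lift and is a homomorphism in $\gamma$. By property (T) the kernel $\Gamma_0$ of
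this homomorphism has finite index. For $\gamma\in\Gamma_0$ we change
$\tilde\gamma$ by a gauge transformation so that the one-form becomes exact, and
by a second one so that it vanishes.

A gauge transformation $g:M_0\to T$ preserves $\lambda(A_0)$ iff $\lambda(dg)=0$.
In that case the periods of $dg$ lie in $\Z^s\cap\ker\lambda=0$. So $g$ is in a
unique way the sum of a constant $t\in T$ and a function $f:M_0\to\ker\lambda$ of
mean zero. In particular
$\tilde\gamma\,\tilde\delta\,(\widetilde{\gamma\delta})^{-1}
=t(\gamma,\delta)+f(\gamma,\delta)$, and $f$ is a $2$-cocycle of $\Gamma_0$ with
values in $L^2(M_0,\ker\lambda)$. This space is zero in the rational case, and
otherwise $f$ is a coboundary by Lemma~\ref{H2}. Correcting the $\tilde\gamma$ by
a primitive, we get maps $\hat\gamma$ of the required form with
$\hat\gamma\hat\delta=\widehat{\gamma\delta}+t(\gamma,\delta)$ almost everywhere.

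The constants cancel on the quotient of $P_0\times P_0$ by the diagonal action of
$T$. This quotient is a $T$-bundle over $M_0\times M_0$ with connection
$A_0\oplus(-A_0)$, and the maps $\hat\gamma\times\hat\gamma$ define an action of
$\Gamma_0$ on it. Induction from $\Gamma_0$ to $\Gamma$ finishes the proof.
\end{pf}

Until Theorem~\ref{main} we fix a prequantized action of $\Gamma$ on $M$. Choose
a Riemannian metric compatible with $\omega$, with distance $d$, and $\iota>0$
such that balls of radius $4\iota$ are strongly convex. For $u\in P_x$ and
$u'\in P_y$ with $d(x,y)<\iota$ let $\tau(u,u')\in T$ be the difference between
$u'$ and the parallel transport of $u$ along the short geodesic. Then
$\tau(u',u)=-\tau(u,u')$. If $x_0,\dots,x_k$ $(k\leq 3)$ are the vertices of a
polygon with sides shorter than $\iota$, and $u_i\in P_{x_i}$, then
\begin{equation}\label{stokes}
 \tau(u_0,u_1)+\dots+\tau(u_k,u_0)=\Omega(x_0,\dots,x_k),
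\end{equation}
where $\Omega$ is the integral of the curvature over a small disc spanning the
polygon, taken modulo $\Z^s$. For $t\in T$ let $\ell(t)$ be the value of
$\lambda$ on the representative of $t$ in $(-\frac12,\frac12]^s$. The function
$\ell$ is additive on elements close to $0$. Whenever the right-hand sides make
sense, put
\begin{equation}
 \theta_\gamma(x):=\tau(u,\hat\gamma u),\qquad
 \sigma_\gamma(x,y):=\tau(\hat\gamma u,\hat\gamma u')-\tau(u,u').
\end{equation}
These do not depend on the choice of $u\in P_x$ and $u'\in P_y$.

\begin{prop}\label{rules}
The following formulae hold wherever their terms are defined.
\begin{enumerate}
\item $\theta_{gh}(x)=\theta_h(x)+\theta_g(hx)-\Omega(x,hx,ghx)$.
\item $\theta_h(y)=\theta_h(x)+\sigma_h(x,y)+\Omega(x,y,hy,hx)$.
\item $\theta_{\gamma h\gamma^{-1}}(\gamma x)=\theta_h(x)+\sigma_\gamma(x,hx)$.
\item $\sigma_g(x,x')=\sigma_g(x,y)-\sigma_g(x',y)+\Omega(gx,gx',gy)-\Omega(x,x',y)$.
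\item For fixed $\gamma$, $\sigma_\gamma(x,y)$ is the class of
$f_\gamma(y)-f_\gamma(x)+b$, where $b\in\R^s$ satisfies $|b|=O(d(x,y))$ and
$\lambda(b)=O(d(x,y)^3)$.
\item If $x_i=\exp_x(rw_i)$ with bounded $w_i$, and $w_{k+1}:=w_0$, then as
$r\to0$ we have $\Omega(x_0,\dots,x_k)\to0$ and
\[
 \ell(\Omega(x_0,\dots,x_k))=\frac{r^2}{2}\sum_{i=0}^k\omega_x(w_i,w_{i+1})+O(r^3).
\]
\end{enumerate}
\end{prop}
\begin{pf}
Parts 1, 2 and 4 are cases of (\ref{stokes}), and part 3 is the definition. Part
6 follows in normal co-ordinates from $\lambda(dA)=\omega$.

For part 5 let $c$ be a horizontal lift of the geodesic from $x$ to $y$, with
endpoints $u$ and $u'$. Then $\tau(u,u')=0$, and
$\tau(\tilde\gamma u,\tilde\gamma u')$ is the class of
$b:=\int_{\tilde\gamma c}A-\int_SdA$. Here $S$ is a surface between the image of
the geodesic under $\gamma$ and the geodesic from $\gamma x$ to $\gamma y$, and it
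can be chosen with area $O(d(x,y)^3)$. The first integral is $O(d(x,y))$. It is
annihilated by $\lambda$ since $\tilde\gamma$ preserves $\lambda(A)$.
\end{pf}

\section{The Taylor formula at small scales}

The $p$-adic factor enters through the next lemma.

\begin{lemma}\label{induce}
Let $U$ be a unitary representation of $\Gamma$ on $\mathcal H$, and $W$ a
continuous unitary representation of $G$ on $\mathcal V$. Let
$I_j:\mathcal V\to\mathcal H$ be linear maps of norm at most $C$ such that
\begin{equation}\label{inter}
 \|U(\gamma)I_jF-I_jW(\gamma)F\|\to0\qquad(\gamma\in\Gamma,\ F\in\mathcal V).
\end{equation}
If $\gamma_j\in\Gamma$ tends to $1$ in $G$, then $\|U(\gamma_j)I_jF-I_jF\|\to0$
for every $F\in\mathcal V$.
\end{lemma}
\begin{pf}
Let $\mathcal E$ be the Hilbert space of measurable maps
$\Phi:G\times H\to\mathcal H$ with $\Phi(\gamma a)=U(\gamma)\Phi(a)$ whose norm is
square integrable over a fundamental domain $\mathcal D$ of $\Gamma$. The group
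$H$ acts on $\mathcal E$ by right translations $R(h)$. Denote the $G$-component
of $a$ by $a_G$. Define $\Phi_j\in\mathcal E$ by $\Phi_j(a):=I_jW(a_G)F$ for
$a\in\mathcal D$. These maps are uniformly bounded, and by (\ref{inter})
\begin{equation}\label{pointwise}
 \|\Phi_j(a)-I_jW(a_G)F\|\to0\qquad\mbox{for every }a\in G\times H.
\end{equation}
Since $\mathcal D$ has finite measure, dominated convergence gives
$\|R(h)\Phi_j-\Phi_j\|\to0$ for each $h\in H$. It then gives
$\|R(\beta)\Phi_j-\Phi_j\|\to0$ for each probability density $\beta$ on $H$. By
property (T) we can choose $\beta$ such that $R(\beta)$ has norm less than $1$ on
the orthogonal complement of the $H$-invariant vectors \cite{BHV08}. So there are
$H$-invariant $\Psi_j\in\mathcal E$ with $\|\Phi_j-\Psi_j\|\to0$.

Regard $\Psi_j$ as a map on $G$ with $\Psi_j(\gamma g)=U(\gamma)\Psi_j(g)$ almost
everywhere. A compact subset of $G\times H$ projects to
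$\Gamma\backslash(G\times H)$ with bounded multiplicity. With (\ref{pointwise})
this shows that $\int_B\|\Psi_j(g)-I_jW(g)F\|^2dg\to0$ for all compact
$B\subset G$. The sets $\gamma_jB$ lie in a common compact set, so
\[
 \int_B\|U(\gamma_j)I_jW(g)F-I_jW(\gamma_jg)F\|^2\,dg\to0 .
\]
Take for $B$ a neighbourhood of $1$ on which $\|W(g)F-F\|\leq\epsilon$. Since
$W(\gamma_j)F\to F$, we obtain $\limsup\|U(\gamma_j)I_jF-I_jF\|\leq2C\epsilon$.
\end{pf}

A {\em scale} is a sequence of $\Gamma$-invariant measurable functions
$r_j:M\to(0,1]$ which tends to $0$ almost everywhere. From now on $x$ is a random
point with law $\mu$, and limits and the symbol $o(\cdot)$ are understood in
probability. Each such statement includes the assertion that its terms are defined
with probability tending to $1$. A statement holds {\em on} sets $X_j$ if the
exceptional events, intersected with $X_j$, have probability tending to $0$.

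\begin{theorem}\label{taylor}
Let $\gamma_j\in\Gamma$ tend to $1$ in $G$, let $(r_j)$ be a scale, and let $L>0$.
Choose $w$ uniformly in the ball of radius $L$ in $T_xM$, and put
$y:=\exp_x(r_j(x)w)$. Then
\begin{enumerate}
\item $\lim_{C\to\infty}\limsup_j\mu\{\|D\gamma_j(x)\|>C\}=0$.
\item $\exp_{\gamma_jx}^{-1}(\gamma_jy)=r_jD\gamma_j(x)w+o(r_j)$.
\item $\sigma_{\gamma_j}(x,y)\to0$ and $\ell(\sigma_{\gamma_j}(x,y))=o(r_j^2)$.
\end{enumerate}
\end{theorem}

No relation between $r_j$ and the word length of $\gamma_j$ is assumed here.

\begin{pf}
By Fatou's lemma it suffices to prove the statements when $x$ has law $\nu$, for
almost every ergodic component $\nu$ of $\mu$. Then the $r_j$ are constants. We
may also assume that all $f_\gamma$ are approximately continuous (with respect to
$\mu$) at $\nu$-almost every point.

Apply Theorem~\ref{known}.2 to the derivative cocycle. We regard $\psi(x)$ as a
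symplectic isomorphism $\R^{2m}\to T_xM$. Since $\gamma_j$ preserves $\nu$, part 1
follows from (\ref{super}).

Let $\mathcal Y$ be the space of pairs $(u,\phi)$ with $u\in P_x$ and
$\phi\in\psi(x)K$. It carries the probability measure built from $\nu$ and the
Haar measures of $T$ and $K$. By (\ref{super}) the formula
\[
 \gamma(u,\phi):=(\hat\gamma u,\gamma\cdot\phi),\qquad
 \gamma\cdot\phi:=D\gamma(x)\,\phi\,\Pi(\gamma)^{-1},
\]
defines a measure preserving action. Let $U$ be the representation of $\Gamma$ on
$\mathcal H:=L^2(\mathcal Y\times P)$ given by the diagonal action, where the
second factor has its smooth measure. On $\mathcal V:=L^2(\R^{2m})$ put
$W(g)F:=F\circ\Pi(g)^{-1}$.

Fix $\kappa\in\R$ and vectors $k_j\in\Z^s$ such that $k_j-\kappa r_j^{-2}\lambda$
is bounded. Let $\chi_j(t):=\exp(2\pi i\langle k_j,t\rangle)$ be the corresponding
characters of $T$. For $u'\in P_y$ with $d(x,y)<\iota$ define
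\[
 (I_jF)(u,\phi,u'):=r_j^{-m}\,F\big(r_j^{-1}\phi^{-1}\exp_x^{-1}y\big)\,
 \chi_j(\tau(u,u')),
\]
and put $I_jF:=0$ elsewhere. Since $\phi$ preserves volume, the norm of
$(I_jF)(u,\phi,\cdot)$ in $L^2(P)$ is at most $C\|F\|$, with $C$ depending only on
the metric.

We check (\ref{inter}). By this bound we may take $F$ continuous with compact
support and argue for fixed $(u,\phi)$. Substitute $y=\exp_x(r_j\phi v)$. For fixed
$\gamma$, both $I_jF$ and $(I_jW(\gamma)F)\circ\gamma$ are supported in a bounded
set of $v$ independent of $j$. On this set the second function equals
\[
 r_j^{-m}F(v+O(r_j))\,\chi_j(\tau(u,u'))\,\chi_j(\sigma_\gamma(x,y)).
\]
By Proposition~\ref{rules}.5 and $\lambda\circ f_\gamma=0$, the last factor is
$1+O(r_j+|f_\gamma(y)-f_\gamma(x)|)$. It tends to $1$ in measure with respect to
$v$, by approximate continuity. This proves (\ref{inter}).

Lemma~\ref{induce} now gives $\|(I_jF)\circ\gamma_j-I_jF\|\to0$. Put
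\[
 v_j:=r_j^{-1}(\gamma_j\cdot\phi)^{-1}\exp^{-1}_{\gamma_jx}(\gamma_jy),
\]
and $F(v_j):=0$ if $d(\gamma_jx,\gamma_jy)\geq\iota$. Then for all continuous $F$
with compact support
\begin{equation}\label{kernel}
 F(v_j)\,\chi_j(\sigma_{\gamma_j}(x,y))-F(v)\to0
\end{equation}
in measure on the product of $\mathcal Y$ with any ball in $\R^{2m}$.

Take first $\kappa=0$ and $k_j=0$. As $F$ is arbitrary, $v_j-v\to0$. With
$w=\phi v$, part 1 and $\Pi(\gamma_j)\to1$, this gives part 2. For any admissible
$k_j$ we then get $\chi_j(\sigma_{\gamma_j}(x,y))\to1$ from (\ref{kernel}). Taking
$\kappa=0$ and for $k_j$ a fixed basis vector, we see that
$\sigma_{\gamma_j}(x,y)\to0$. For general $\kappa$ it follows that
\[
 \exp\big(2\pi i\kappa\,r_j^{-2}\ell(\sigma_{\gamma_j}(x,y))\big)\to1 .
\]
This holds for every real $\kappa$, so L\'evy's continuity theorem completes the
proof of part 3.
\end{pf}

The random point $y$ can be replaced by a nearby point of the orbit of $x$.

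\begin{cor}\label{transfer}
Let $g_j,h_j\in\Gamma$ with $g_j\to1$ in $G$, and let $(r_j)$ be a scale. Put
$x':=h_jx$, and suppose that $d(x,x')=o(r_j)$ on sets $X_j$. Then, on $X_j$,
\[
 d(g_jx,g_jx')=o(r_j),\qquad\sigma_{g_j}(x,x')\to0,\qquad
 \ell(\sigma_{g_j}(x,x'))=o(r_j^2).
\]
\end{cor}
\begin{pf}
Choose $y$ as in Theorem~\ref{taylor} with $L=\epsilon$. The map $h_j$ preserves
$\mu$ and $r_j$. So, on the event that $r_j$ is small and
$d(x,x')\leq\epsilon r_j$, the law of $(x',y)$ is bounded by a constant times the
law of the pair in Theorem~\ref{taylor} with $L=2\epsilon$. Hence that theorem
applies to both $(x,y)$ and $(x',y)$, and
\[
 d(g_jx,g_jx')\leq\big(\epsilon\|Dg_j(x)\|+2\epsilon\|Dg_j(x')\|+o(1)\big)r_j .
\]
Since $\epsilon$ is arbitrary, Theorem~\ref{taylor}.1 gives the first claim. Each
of the two triangles in Proposition~\ref{rules}.4 now has one side $o(r_j)$, and
its other sides divided by $r_j$ are bounded in probability. The remaining claims
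follow from Proposition~\ref{rules}.6 and Theorem~\ref{taylor}.3.
\end{pf}

Call a sequence $h=(h_j)$ in $\Gamma$ {\em null} if $h_j\to1$ in $G$ and
$\hat h_j$ tends to the identity of $P$ in measure. The second condition means
that $d(x,h_jx)\to0$ and $\theta_{h_j}(x)\to0$. It is also equivalent to strong
convergence of the associated unitary operators on $L^2(P)$ to $1$. So the null
sequences form a group $\N$, on which $\Gamma$ acts by conjugation.

\begin{lemma}\label{null}
There are nonzero $t_j\in\Z[1/p]$ such that $(e_{12}(t_j))$ is null.
\end{lemma}
\begin{pf}
Put $g_i:=e_{12}(p^{-i})$. For small $r$ let $A_r$ be the operator on $L^2(P)$
whose value at $u\in P_x$ is the average over the points $u'\in P_y$ with
$d(x,y)\leq r$ and with $\tau(u,u')$ at distance at most $r$ from $0$. It has a
bounded kernel and is therefore compact. Let $\xi$ be a continuous function on
$P$. By Theorem~\ref{taylor}, the norm
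$\|A_r(\xi\circ\hat g_i)-\xi\circ\hat g_i\|$ tends to zero along every sequence
with $i\to\infty$ and $r\to0$. Hence
\[
 \lim_{r\to0}\ \limsup_{i\to\infty}\|A_r(\xi\circ\hat g_i)-\xi\circ\hat g_i\|=0,
\]
and the sequence $(\xi\circ\hat g_i)$ is totally bounded in $L^2(P)$. Apply this to
the co-ordinates of an embedding of $P$ into Euclidean space. We find
$i_1<i_2<\cdots$ such that $(\hat g_{i_j})$ is a Cauchy sequence in measure. These
maps preserve the measure, so $(g_{i_{j+1}}g_{i_j}^{-1})$ is null.
\end{pf}

\section{Computation of the displacement}

We measure the displacement of $h\in\Gamma$ at $x$ by
\begin{equation}
 \rho_h(x):=d(x,hx)+|\ell(\theta_h(x))|^{1/2},
\end{equation}
and put $\rho_h(x):=\infty$ if $d(x,hx)\geq\iota$. For a null sequence the first
term is negligible at every scale.

\begin{lemma}\label{vertical}
Let $h\in\N$, let $(r_j)$ be a scale, and let $C>0$. Then $d(x,h_jx)=o(r_j)$ on the
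sets $\{\rho_{h_j}\leq Cr_j\}$.
\end{lemma}
\begin{pf}
Fix $\epsilon,\delta\in(0,1)$ and put
$X_j:=\{\rho_{h_j}\leq Cr_j,\ d(x,h_jx)\geq\epsilon r_j\}$. We have to show that
$\mu(X_j)\to0$.

Put $C':=5C^2+2C+1$. Choose $L$ so large that every polynomial $q$ of degree at
most $2$ on $\R^{2m}$ with $|\nabla q(0)|\geq\epsilon/2$ satisfies $|q|\leq C'$ on
at most a fraction $\delta$ of the ball of radius $L$. This is possible: the norm
of $w\mapsto q(Lw)$ tends to infinity with $L$, uniformly in $q$, and by
compactness the volume of $\{|w|\leq1,\ |q_1(w)|\leq\eta\}$ tends to $0$ with
$\eta$, uniformly for polynomials $q_1$ of degree at most $2$ and norm $1$.

By Theorem~\ref{taylor} and Markov's inequality there are subsets
$X_j'\subset X_j$ with $\limsup\mu(X_j\setminus X_j')\leq\delta$ and the following
properties. On $X'_j$ the derivatives $Dh_j(x)$ are uniformly bounded, and $r_j(x)$
and $\theta_{h_j}(x)$ tend to $0$ uniformly. Moreover, parts 2 and 3 of
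Theorem~\ref{taylor} hold uniformly for $x\in X_j'$ and for $w$ outside a subset,
depending on $x$ and $j$, which fills at most a fraction $\delta$ of the ball of
radius $L$.

Take such $x$ and $w$. Write $r=r_j(x)$, $y=\exp_x(rw)$ and $h_jx=\exp_x(rb)$, so
that $\epsilon\leq|b|\leq C$. Let $B$ be $Dh_j(x)$ followed by parallel transport
back to $T_xM$. Then $h_jy=\exp_x(r(b+Bw+o(1)))$. By parts 2 and 6 of
Proposition~\ref{rules},
\begin{eqnarray*}
 r^{-1}d(y,h_jy)&=&|b+(B-1)w|+o(1),\\
 r^{-2}\ell(\theta_{h_j}(y))&=&r^{-2}\ell(\theta_{h_j}(x))+Q(w)+o(1),
\end{eqnarray*}
where
\[
 Q(w):=\tfrac12\,\omega_x((1+B)w,b)+\tfrac12\,\omega_x(w,Bw).
\]
For large $j$ the inequality $\rho_{h_j}(y)\leq2Cr$ therefore implies both
$|b+(B-1)w|\leq C'$ and $|Q(w)|\leq C'$. If $\|B-1\|\geq1$, the component of
$b+(B-1)w$ in a suitable direction has a gradient of norm at least $1$. If
$\|B-1\|<1$, all singular values of $1+B$ are at least $1$, so
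$|\nabla Q(0)|\geq\epsilon/2$. In either case the choice of $L$ gives, for large $j$
and all $x\in X_j'$,
\begin{equation}\label{sparse}
 \mu\{y\in\mathcal B(x,Lr_j(x)):\rho_{h_j}(y)\leq2Cr_j(x)\}
 \leq3\delta\,\mu(\mathcal B(x,Lr_j(x))),
\end{equation}
where $\mathcal B$ denotes a metric ball.

By Vitali's covering lemma there are points $x_i\in X_j'$ such that the balls
$\mathcal B(x_i,Lr_j(x_i)/5)$ are disjoint, and such that every $x\in X_j'$ lies in
some $\mathcal B(x_i,Lr_j(x_i))$ with $r_j(x)\leq2r_j(x_i)$. Then
$\rho_{h_j}(x)\leq2Cr_j(x_i)$. So the sets in (\ref{sparse}) which belong to the
$x_i$ cover $X_j'$, and $\mu(X_j')\leq3\delta\cdot6^{2m}$ for large $j$. As $\delta$
is arbitrary, the lemma follows.
\end{pf}

Fix a scale and a countable subgroup $\N_0\subset\N$ normalized by $\Gamma$. For
$h\in\N_0$ consider the random variable
\[
 Z_j(h)(x):=\big(r_j^{-1}d(x,h_jx),\ r_j^{-2}\ell(\theta_{h_j}(x))\big)
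\]
with values in the sphere $\R^2\cup\{\infty\}$, where $Z_j(h)(x):=\infty$ if
$d(x,h_jx)\geq\iota$. After passing to a subsequence, the joint law of the family
$(Z_j(h))_{h\in\N_0}$ converges. By Lemma~\ref{vertical} the limit takes its values
in $(\{0\}\times\R)\cup\{\infty\}$. We regard it as a random function
$z:\N_0\to\R\cup\{\infty\}$. The ratios $\rho_{h_j}/r_j$ converge jointly in law to
the variables $|z(h)|^{1/2}$.

\begin{prop}\label{moment}
\begin{enumerate}
\item For $\gamma\in\Gamma$ and $h\in\N_0$ the spherical distance between
$Z_j(\gamma h\gamma^{-1})(\gamma x)$ and $Z_j(h)(x)$ tends to $0$. In particular,
the law of $z$ is invariant under conjugation by $\Gamma$.
\item Almost surely $\{h:z(h)\neq\infty\}$ is a subgroup of $\N_0$, and $z$ is a
homomorphism from this subgroup to $\R$.
\end{enumerate}
\end{prop}
\begin{pf}
1. On $\{\rho_{h_j}\leq Cr_j\}$ we have $d(x,h_jx)=o(r_j)$, hence also
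$d(\gamma x,\gamma h_jx)=o(r_j)$. By Lusin's theorem
$f_\gamma(h_jx)-f_\gamma(x)\to0$. Parts 3 and 5 of Proposition~\ref{rules} then show
that the second co-ordinates differ by $o(1)$. The same argument for $\gamma^{-1}$
covers the sets $\{\rho_{\gamma h_j\gamma^{-1}}(\gamma x)\leq Cr_j\}$. Outside these
two families of sets both points are as close to $\infty$ as we wish, if $C$ is
large.

2. Clearly $z(1)=0$. Let $g,h\in\N_0$ and $k:=gh^{-1}$. We work on the sets where
$\rho_{g_j}$ and $\rho_{h_j}$ are at most $Cr_j$. By Lemma~\ref{vertical} the points
$x$, $x':=h_jx$ and $g_jx=k_jx'$ are at mutual distance $o(r_j)$. By
Proposition~\ref{rules}.1 we get $\theta_{k_j}(x')\to0$ and
\[
 \ell(\theta_{k_j}(x'))=\ell(\theta_{g_j}(x))-\ell(\theta_{h_j}(x))+o(r_j^2).
\]
Corollary~\ref{transfer}, applied to $k_j$ and $h_j$, gives $d(x,k_jx)=o(r_j)$.
Together with Proposition~\ref{rules}.2 it also gives
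$\ell(\theta_{k_j}(x))=\ell(\theta_{k_j}(x'))+o(r_j^2)$. Since $C$ is arbitrary,
$z(gh^{-1})=z(g)-z(h)$ holds almost surely where $z(g)$ and $z(h)$ are finite.
\end{pf}

Two algebraic facts are needed to exploit this. The first one is standard.

\begin{lemma}\label{Z2}
\begin{enumerate}
\item A random subgroup of $\Z^2$ with $\SL_2(\Z)$-invariant law is almost surely
trivial or of finite index.
\item A random linear form on $\R^2$ with $\SL_2(\Z)$-invariant law is almost surely
zero.
\end{enumerate}
\end{lemma}
\begin{pf}
1. There are countably many subgroups of rank one, and each has an infinite orbit.\\
2. By Poincar\'e's theorem almost every form is recurrent under each of the two
elementary unipotent matrices. Only the zero form has this property.
\end{pf}

Let $\X$ be the set of $n\times n$ matrices over $\Z[1/p]$ of rank at most one and
trace zero. Every $Y\in\X$ has the form $c\,vw$, where $c\in\Z[1/p]$, $v$ is a
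primitive integral column, $w$ is a primitive integral row, and $wv=0$. Since
$n\geq3$, such a $Y$ is conjugate under $\Gamma$ to $cE_{12}$, and also to $Y/p$.
Thus $Y$ is an integral multiple of a conjugate of $E_{12}$. With $t_j$ as in
Lemma~\ref{null}, the sequence
\[
 [Y]:=(1+t_jY)_j
\]
is therefore null. From now on $\N_0$ is the group generated by all $[Y]$,
$Y\in\X$. The element $[vw]$ is multiplicative in $v$ for fixed $w$, and in $w$ for
fixed $v$, as long as $wv=0$. Let $\X_0\subset\X$ be the finite set of matrices with
entries in $\{0,\pm1\}$.

\begin{lemma}\label{fingen}
The group $\mathcal T$ generated by the $[Y]$ with $Y\in\X_0$ contains $[Y]$ for
every integral $Y\in\X$.
\end{lemma}
\begin{pf}
Let first $n=3$. Call $v\in\Z^3$ {\em good} if $[vw]\in\mathcal T$ for all integral
rows $w$ with $wv=0$. With $v$ also $-v$ is good. We use the following rule: if
$v=a+b=a'+b'$, where $a,b,a',b'$ are good and $(a,b,a')$ is a basis of $\Z^3$, then
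$v$ is good. Indeed, in terms of the dual basis the annihilator of $v$ is generated
by $a'^*$ and $a^*-b^*$. The first annihilates $a$ and $b$, and the second
annihilates $a'$ and $b'$.

Call a basis $(b_1,b_2,b_3)$ good if its three vectors and their sum are good. The
standard basis is good. For a good basis apply the rule successively, and for all
permutations of the indices, to
\begin{eqnarray*}
 b_1+b_2&=&(b_1+b_2+b_3)+(-b_3),\\
 b_2+(-b_1)&=&(b_2+b_3)+(-b_1-b_3),\\
 (b_2-b_1)+b_3&=&b_2+(b_3-b_1),\\
 (b_1+b_2)+(b_2+b_3)&=&b_2+(b_1+b_2+b_3).
\end{eqnarray*}
It follows that the bases $(-b_1,b_2,b_3)$ and $(b_1+b_2,b_2,b_3)$ are good. These
moves and the permutations lead from any basis to any other. So every primitive
vector is good, which is the claim for $n=3$.

For general $n$ this covers all $Y$ supported in a principal $3\times3$ block. Let
$v=\sum v_a\varepsilon_a$ be primitive, where $(\varepsilon_a)$ is the standard
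basis. Its annihilator is generated by the rows
$w_{ab}:=v_b\varepsilon_a^*-v_a\varepsilon_b^*$. Finally
\[
 [vw_{ab}]=[(v_a\varepsilon_a+v_b\varepsilon_b)w_{ab}]
 \prod_{c\neq a,b}[v_c\varepsilon_cw_{ab}],
\]
and each factor is supported in such a block.
\end{pf}

\begin{prop}\label{fixed}
In a prequantized action of $\Gamma$, some $e_{12}(t)$ with $t\neq0$ fixes a subset
of $M$ of positive measure pointwise.
\end{prop}
\begin{pf}
Suppose not. Then
\[
 R_j:=\max_{Y\in\X_0}\rho_{1+t_jY}
\]
is positive almost everywhere, and $R_j\to0$ in probability. Let $\mathcal I$ be the
$\sigma$-algebra of invariant sets, and let $r_j$ be the lower conditional median of
$\min(R_j,1)$ given $\mathcal I$. Then $r_j>0$ and
$\mu\{r_j>\epsilon\}\leq2\mu\{R_j>\epsilon\}$. After passing to a subsequence,
$(r_j)$ is a scale and the random function $z$ exists.

We claim that almost surely
\begin{equation}\label{zeroinf}
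 z([Y])\in\{0,\infty\}\qquad\mbox{for all }Y\in\X .
\end{equation}
The map $v\mapsto[v_1E_{13}+v_2E_{23}]$ is a homomorphism $\Z^2\to\N_0$, equivariant
for the upper left block $\SL_2(\Z)\subset\Gamma$. By Proposition~\ref{moment} and
Lemma~\ref{Z2}.1, the set of $v$ at which $z$ is finite is zero or a subgroup of
finite index. In the second case $z$ extends from it to a linear form on $\R^2$,
which vanishes by Lemma~\ref{Z2}.2. This proves (\ref{zeroinf}) for the integral
multiples of $E_{13}$, and every $Y$ is conjugate to one of these.

Let $\mathcal A$ be the event that $z([Y])=0$ for all $Y\in\X$, and $\mathcal A_0$
the event that this holds for all $Y\in\X_0$. These events agree almost surely.
Indeed, on $\mathcal A_0$ we have $z([Y])=0$ for all integral $Y$, by
Lemma~\ref{fingen} and Proposition~\ref{moment}.2. Moreover, the event
$\{z([Y/p])=0\}$ is almost surely contained in $\{z([Y])=0\}$, and the two have the
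same probability because $Y/p$ and $Y$ are conjugate.

The event $\mathcal A$ is invariant under conjugation, so it agrees almost surely
with every conjugate of $\mathcal A_0$. By Proposition~\ref{moment}.1 and
(\ref{zeroinf}), for each $\gamma\in\Gamma$ the pair
$(R_j(x)/r_j,\,R_j(\gamma x)/r_j)$ converges in law to a pair which equals $(0,0)$ on
$\mathcal A$ and $(\infty,\infty)$ elsewhere. For the sets $B_j:=\{R_j\leq r_j\}$
this gives
\[
 \mu(B_j\,\triangle\,\gamma^{-1}B_j)\to0,\qquad\mu\{R_j=r_j\}\to0 .
\]
By the first relation and property (T) of $\Gamma$,
$\|1_{B_j}-\mathbb E(1_{B_j}|\mathcal I)\|_2\to0$. By the second relation and the
definition of the median, $\mathbb E(1_{B_j}|\mathcal I)\to\frac12$ in $L^2$. This is
impossible, since $\|1_{B_j}-\frac12\|_2=\frac12$.
\end{pf}

We can now prove the result announced in the introduction.

\begin{theorem}\label{main}
Let $p$ be a prime, let $\Gamma'$ be a subgroup of finite index in $\SL_n(\Z[1/p])$,
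and let $(M_0,\omega_0)$ be a closed symplectic manifold. Assume that $n\geq4$, or
that $n=3$ and $[\omega_0]$ is rational. Then every homomorphism from $\Gamma'$ to
the group of symplectomorphisms of $(M_0,\omega_0)$ has finite image.
\end{theorem}
\begin{pf}
Passing to a subgroup of finite index, we may assume that $M_0$ is connected and of
positive dimension. Let $\Gamma_0$ and $M$ be as in Proposition~\ref{lift}. Let
$F_{ab}\subset M$ be the set of points fixed by $e_{ab}(N)$ for some integer
$N\geq1$. By Proposition~\ref{fixed}, $\mu(F_{12})>0$.

For distinct $a,b,c$ the elements $e_{ac}(1)$ and $e_{bc}(1)$ generate a copy of
$\Z^2$ normalized by a block $\SL_2(\Z)$. Lemma~\ref{Z2}.1, applied to the stabilizer
of $x$ in this copy, shows that $F_{ac}=F_{bc}$ up to a null set. Likewise
$F_{ca}=F_{cb}$. So all the sets $F_{ab}$ agree up to null sets. Consequently, for
some $N$ the group $E$ generated by all $e_{ab}(N)$ fixes a set of positive measure
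pointwise.

At a density point of this set $E$ acts trivially on the tangent space. Furthermore
$\mathrm{Hom}(E,\R)=0$, because $e_{ab}(N)^N$ is the commutator of $e_{ac}(N)$ and
$e_{cb}(N)$. By Theorem~\ref{known}.4, $E$ acts trivially on a component of $M$.
Hence a conjugate of $E$ lies in $\Gamma_0$ and acts trivially on $M_0$. The kernel
of the action of $\Gamma'$ is thus infinite, and it has finite index by
Theorem~\ref{known}.1.
\end{pf}

\begin{rems}\rm
\begin{enumerate}
\item Let $n\geq4$ and let $k$ be a field of characteristic zero. Every action of the
abstract group $\SL_n(k)$ by symplectomorphisms of a closed manifold is trivial,
since its kernel is a noncentral normal subgroup. This applies in particular to the
countable group $\SL_n(\Q)$. For actions of that group without an invariant
symplectic form see \cite{GC26}.
\item By the normal subgroup theorem \cite{Mar91}, the conclusion of
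Theorem~\ref{main} holds for every irreducible $S$-arithmetic lattice which contains
a finite index subgroup of $\SL_4(\Z[1/p])$. Examples are $\SL_n(\Z[1/N])$ and
$\Sp_{2n}(\Z[1/N])$ with $n\geq4$ and $N\geq2$.
\item The theorem fails for $\SL_n(\Z)$, which acts faithfully and symplectically on
the torus $T^*\R^n/\Z^{2n}$. That action is not Hamiltonian. The Hamiltonian problem
for $\SL_n(\Z)$ is not decided here, and neither is the case of $\SL_3(\Z[1/p])$ with
an irrational symplectic class.
\end{enumerate}
\end{rems}

\begin{thebibliography}{99}
\bibitem{BS23} U.~Bader, R.~Sauer: Higher Kazhdan property and unitary cohomology of
arithmetic groups. arXiv:2308.06517.
\bibitem{BHV08} B.~Bekka, P.~de la Harpe, A.~Valette: {\em Kazhdan's Property (T).}
Cambridge University Press, 2008.
\bibitem{BFH20} A.~Brown, D.~Fisher, S.~Hurtado: Zimmer's conjecture for actions of
$\SL(m,\Z)$. Invent. Math. {\bf 221} (2020), 1001--1060.
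\bibitem{Cas74} W.~Casselman: On a $p$-adic vanishing theorem of Garland. Bull. Amer.
Math. Soc. {\bf 80} (1974), 1001--1004.
\bibitem{CP22} L.~Charles, L.~Polterovich: Asymptotic representations of Hamiltonian
diffeomorphisms and quantization. Groups Geom. Dyn. {\bf 16} (2022).
\bibitem{Del95} T.~Delzant: Sous-alg\`ebres de dimension finie de l'alg\`ebre des
champs hamiltoniens. Preprint, 1995.
\bibitem{Fis11} D.~Fisher: Groups acting on manifolds: around the Zimmer program. In:
{\em Geometry, Rigidity, and Group Actions}, University of Chicago Press, 2011.
\bibitem{FM03} D.~Fisher, G.~A.~Margulis: Local rigidity for cocycles. Surveys in
Differential Geometry {\bf 8} (2003), 191--234.
\bibitem{FH03} J.~Franks, M.~Handel: Area preserving group actions on surfaces. Geom.
Topol. {\bf 7} (2003), 757--771.
\bibitem{Gar73} H.~Garland: $p$-adic curvature and the cohomology of discrete
subgroups of $p$-adic groups. Ann. of Math. {\bf 97} (1973), 375--423.
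\bibitem{GC26} S.~Gonen Cohen: Discontinuous actions of rational special linear
groups on manifolds. arXiv:2610.15653.
\bibitem{vdK74} W.~van der Kallen: The Schur multipliers of $\SL(3,\Z)$ and
$\SL(4,\Z)$. Math. Ann. {\bf 212} (1974), 47--49.
\bibitem{KLM23} J.~K\k{e}dra, A.~Libman, B.~Martin: Strong and uniform boundedness of
groups. J. Topol. Anal. {\bf 15} (2023).
\bibitem{Kos70} B.~Kostant: Quantization and unitary representations. Lecture Notes in
Math. {\bf 170}, Springer, 1970, 87--208.
\bibitem{Mar91} G.~A.~Margulis: {\em Discrete Subgroups of Semisimple Lie Groups.}
Springer, 1991.
\bibitem{Pan89} P.~Pansu: M\'etriques de Carnot--Carath\'eodory et quasiisom\'etries
des espaces sym\'etriques de rang un. Ann. of Math. {\bf 129} (1989), 1--60.
\bibitem{Pol02} L.~Polterovich: Growth of maps, distortion in groups and symplectic
geometry. Invent. Math. {\bf 150} (2002), 655--686.
\bibitem{Sha00} Y.~Shalom: Rigidity of commensurators and irreducible lattices.
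Invent. Math. {\bf 141} (2000), 1--54.
\bibitem{Thu74} W.~P.~Thurston: A generalization of the Reeb stability theorem.
Topology {\bf 13} (1974), 347--352.
\bibitem{Zim91} R.~J.~Zimmer: Spectrum, entropy, and geometric data for smooth actions
of Kazhdan groups. Israel J. Math. {\bf 75} (1991), 65--80.
\end{thebibliography}

\end{document}
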